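\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Nm}{\mathfrak{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\title{Simultaneous prime values of cubic and linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
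\begin{document}
\maketitle

\begin{abstract}
Let $C\in\Z[x,y]$ be an irreducible cubic form. We prove that $C$ and a linear form $L$ are simultaneously prime infinitely often, for all but a bounded number of the forms $L$ that meet the necessary local conditions. We also prove that some cubic form takes infinitely many prime values at pairs of primes.
\end{abstract}

\section{Introduction}
Call a system of binary forms $P_1,\dots,P_n\in\Z[x,y]$ \emph{admissible} if the forms are irreducible and pairwise non-proportional, and no prime divides every value of their product. Schinzel's hypothesis predicts that, for every admissible system,
\begin{equation}\label{eq:H}
P_1(v),\dots,P_n(v)\ \text{are all prime for infinitely many } v\in\Z^2 .
\end{equation}
(We count $-p$ as a prime.) Sieves alone cannot prove this, because of the parity problem. The same obstacle stands in the way of Chowla's conjecture that the Liouville function averages to zero on the values of $P_1\cdots P_n$.

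Helfgott (\cite{He1}, \cite{He2}) proved Chowla's conjecture for forms of degree $3$, and Frantzikinakis and Host (\cite{FH}) treated products of linear forms with one quadratic form. We know (\ref{eq:H}) for linear forms by the work of Green, Tao and Ziegler (\cite{GT}, \cite{GTZ}). Fouvry and Iwaniec (\cite{FI}) proved it for the system $x$, $x^2+y^2$; Green and Sawhney (\cite{GS}) for $x$, $y$, $x^2+ny^2$; Achenjang and Woo (\cite{AW}) for an imaginary quadratic norm form together with any number of linear forms. Heath-Brown (\cite{HB2}) and Heath-Brown and Moroz (\cite{HM}) proved it for a single cubic form. We know of no earlier case of (\ref{eq:H}) in which a cubic form is accompanied by another form.

We prove (\ref{eq:H}) for the admissible pairs $(C,L)$, where $C$ is any given cubic form and $L$ is linear, apart from a number of $L$ bounded by an absolute constant (Corollary \ref{cor:one}). For example, for all but finitely many integers $a$, there are infinitely many primes $x^3+2y^3$ such that $x+ay$ is also prime. For every $C$ and every $m$, we prove (\ref{eq:H}) for almost all admissible systems $(C,L_1,\dots,L_m)$. Each of these systems is shown to be prime infinitely often, whereas results on average such as \cite{SS} give finitely many prime values for each system. We also show that there are cubic forms $C$ with $C(p,p')$ prime for infinitely many pairs of primes $p$, $p'$, and that there are arbitrarily large systems of cubic forms satisfying (\ref{eq:H}). All of this follows from Theorem \ref{thm:main}.

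We do not determine the exceptional forms, of which there should be none. In particular, we do not settle the pair $x^3+2y^3$, $y$. We obtain no asymptotic formula, and we do not prove Chowla's conjecture for $CL$.

The argument has two parts. In \S\ref{sec:bv} we construct a minorant for the prime values of $C$ that is well distributed in lattices of index up to a power of the range. The bilinear estimate behind it follows the plan of \cite{HB2}, but has to be carried through on average over the lattices. It shows that $C$ is prime with probability bounded below under the weights of Maynard and Tao (\cite{Ma}, \cite{Po}), however many linear forms are being sifted at the same time. In \S\ref{sec:main} we show that, under these weights, some linear form is prime with probability close to $1$. The two events must therefore meet. Second moments have been used with such weights by Banks, Freiberg and Maynard (\cite{BFM}) and by McGrath (\cite{Mc}). Here we can evaluate the second moment for primes asymptotically, because two linear forms in two variables are independent coordinates.

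\section{Preliminaries}
\subsection{Notation}
Throughout, $N$ is large, $\eta=10^{-6}$, and
\[X=N^3,\quad \cL=\log N,\quad Q=N^{\eta/2},\quad z_0=e^{\cL^{2/3}},\quad z=X^{1/7},\quad W=\prod_{p\le\log\log\log N}p .\]
Thus $W\le\cL$, and any fixed prime divides $W$. A quantity is \emph{negligible} if it is $O_A(N^2\cL^{-A})$ for every $A$. Implied constants may depend on the forms and on fixed smooth weights. The letter $q$ denotes a squarefree number prime to $W$, and $\tau$ is the divisor function.

\subsection{Cubic forms and ideals}
Fix a primitive irreducible cubic form $C$. Write $C(x,y)=c_0N_{K/\Q}(x-\vartheta y)$, where $K=\Q(\vartheta)$. For $v=(x,y)\ne0$, put
\[\omega(v)=c_0(x-\vartheta y),\qquad \fc=(c_0,c_0\vartheta),\qquad \fn(v)=\omega(v)\fc^{-1}.\]
By Gauss's lemma, $\fc$ has norm $\Nm\fc=c_0^2$. Hence $\fn(v)$ is an integral ideal of norm $|C(v)|$.

Functions on ideals matter to us only on norms $O(X)$, and $*$ is their Dirichlet convolution. A function on $\R^+$ is regarded as a function on ideals through the norm. An ideal is \emph{$z$-rough} if its norm has no prime factor below $z$. We write $1_z$ for the indicator function of such ideals, and likewise for $z_0$.

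We use the fundamental lemma of the sieve (\cite{IK}, Lemma 6.3) in the following form: in bounded dimension, sifting by the primes below $z_0$ with level $z_0^s$ gives the expected main term with relative error $O(e^{-s})$. We always take $s=\cL^{1/6}$, so that the level is $N^{o(1)}$. With Weber's count of ideals, this gives
\begin{equation}\label{eq:rough}
\sum_{\Nm\fb\le x}1_{z_0}(\fb)=\Pi_Kx+O_A(x\cL^{-A})\qquad(x\ge X^{1/4}),
\end{equation}
where
\[\Pi_K=\operatorname*{Res}_{s=1}\zeta_K(s)\prod_{p<z_0}\prod_{\fp|p}\Big(1-\frac1{\Nm\fp}\Big)\sim\prod_{p<z_0}\Big(1-\frac1p\Big).\]
If $p^2|\Nm\fb$, then $\fb$ has a divisor of norm $p^2$ or $p^3$. Therefore
\begin{equation}\label{eq:sq}
\#\{\fb\ \text{$z_0$-rough}:\ \Nm\fb\le x,\ \Nm\fb\text{ not squarefree}\}\ll x/z_0 .
\end{equation}

For a unitary Hecke character $\chi$ of $K$, let $\|\chi\|$ be the norm of its modulus, multiplied by one plus the size of its archimedean parameters. Every $\chi$ is of the form $\chi_0\Nm^{it}$ with $\chi_0$ \emph{normalized}, that is, trivial on the diagonally embedded positive reals. By Mitsui's prime number theorem (\cite{Mi}),
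\begin{equation}\label{eq:mitsui}
\sum_{\Nm\fp\le x}\chi(\fp)\ll_A x(\log x)^{-A}
\end{equation}
for $\chi$ normalized and non-principal with $\|\chi\|\le(\log x)^A$.

A real function supported on $z_0$-rough ideals is \emph{tame} if it is $O(\cL^2)$. A tame function $d$ is \emph{regular} if $d\ll\cL$ and, for every $A$,
\begin{equation}\label{eq:reg}
\sum_{1<\Nm\fb\le x}d(\fb)\chi(\fb)\ll_Ax\cL^{-A}
\end{equation}
for $X^{1/3}\le x\le X$ and all normalized non-principal $\chi$ with $\|\chi\|\le\cL^A$.

\begin{lem}\label{lem:reg}
Let $d$ be a multiplicative function with values in $[0,1]$, supported on $z_0$-rough ideals. Suppose that, on primes of degree one, $d$ is a non-decreasing function of the norm. Then (\ref{eq:reg}) holds for all $x\le X$, uniformly in $d$.
\end{lem}
\begin{proof}
Outside the ideals counted in (\ref{eq:sq}), we have
\[d(\fb)\log\Nm\fb=\sum_{\fm\fp=\fb}d(\fm)d(\fp)\log\Nm\fp,\]
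where $\fp$ has degree one. Both sides are always $O(\cL)$. Multiply by $\chi(\fb)$ and sum. The sum over $\fp$ vanishes unless $x/\Nm\fm\ge z_0$, and it is then $O_A(x\cL^{-A}/\Nm\fm)$ by (\ref{eq:mitsui}). Sum over $\fm$, and remove the logarithm by partial summation.
\end{proof}

\subsection{Lattices and the large sieve}
\begin{lem}\label{lem:lat}
Let $\Gamma\subset\Z^2$ be a lattice of index $n$ whose shortest non-zero vector has length $\lambda$.

(i) $\Gamma$ contains $O(1+N^2/n)$ primitive vectors of $\Z^2$ of length at most $N$.

(ii) Let $\psi$ be supported in a fixed ball, with Lipschitz constant at most $Y$. Then, for every $u$,
\[\sum_{v\in u+\Gamma}\psi(v/N)=\frac{N^2}n\int\psi+O\big(Y(1+N/\lambda)\big).\]
\end{lem}
\begin{proof}
The second successive minimum is $\lambda_2\asymp n/\lambda$. If $\lambda_2>N$, the vectors in (i) are collinear, and the sum and the main term in (ii) are both within the error term. Otherwise, tile the plane by fundamental parallelograms of diameter $O(\lambda_2)$.
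\end{proof}

The next lemma is essentially Heath-Brown's large sieve inequality (\cite{HB2}, \S13). We write $\widehat F(\xi)=\sum_\bb F(\bb)e^{2\pi i\xi\cdot\bb}$.

\begin{lem}\label{lem:ls}
Let $F:\Z^3\to\R$ be supported on $|\bb|\ll V$, and let $1\le R\le V$. Let $\xi$ run over the points of $\R^3/\Z^3$ whose order lies in $[R,2R)$. Then, for every $\zeta\in\R^3$,
\[\sum_\xi|\widehat F(\xi+\zeta)|^2\ll(1+R^2/V)\,V^3\sum_\bb F(\bb)^2 .\]
\end{lem}
\begin{proof}
By the large sieve in three dimensions (\cite{Hu}), the left side is $\ll kV^3\sum F^2$ if no cube of side $1/V$ holds more than $k$ of the points. Let such a cube contain $\xi$, of order $r$. If it also contains a point of order $r'$, then $r'\xi$ lies within $\epsilon=2R/V$ of $0$. Each $r'$ accounts for $O(1)$ points of the cube, and distinct $r'$ give distinct points $r'\xi$. The lattice $\Z^3+\Z\xi$ has successive minima $\lambda_i\le1$ with product $\asymp1/r$. It therefore has $\ll\prod(1+\epsilon/\lambda_i)\ll1+\epsilon r$ points within $\epsilon$ of $0$.
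\end{proof}

\subsection{Linear bounds}
Let $v_0$ be a class modulo $W$ with $\gcd(C(v_0),W)=1$. Let $\phi$ be a smooth real function on $\R^2$ with compact support on which $C\ne0$. Define $\Omega$ by requiring that
\[\int\phi(u)\psi(|C(u)|)\,du=\int\Omega(t)\psi(t)\,dt\]
for all continuous $\psi$. It is smooth, with compact support in $(0,\infty)$.

For given $q$, we let $\Gamma$ range over the lattices $\Z u+q\Z^2$ with $\gcd(C(u),q)=1$. They have index $q$, and
\begin{equation}\label{eq:trans}
p|C(v)\iff p|v\qquad\text{for } v\in\Gamma,\ p|q .
\end{equation}
For a function $h$ on ideals, put
\[\cA_\Gamma(h)=\sum_{\substack{v\in\Gamma\\ v\equiv v_0\bmod W}}\phi(v/N)h(\fn(v)),\qquad \cB(h)=\frac1X\sum_\fn\Omega(\Nm\fn/X)h(\fn).\]
Let $g(p)$ be the proportion of $v$ modulo $p$ with $p|C(v)$. Define
\[\Pi_C=\prod_{\substack{p<z_0\\ p\nmid W}}(1-g(p)),\qquad \gamma(q)=\prod_{\substack{p|q\\ p<z_0}}\frac{1-1/p}{1-g(p)},\qquad \kappa=\frac{N^2\Pi_C}{W^2\Pi_K}.\]
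The series $\sum(g(p)-1/p)$ converges by the prime ideal theorem, and so $\kappa\sim N^2/(W\varphi(W))$. The quantity we have to bound is
\[\cE(h)=\sum_{q\le Q}\max_\Gamma\Big|\cA_\Gamma(h)-\kappa\frac{\gamma(q)}q\cB(h)\Big| .\]

\begin{lem}\label{lem:sq}
Let $h\ll\cL^{O(1)}\tau$ be supported on $z_0$-rough ideals whose norm is not squarefree. Then $\sum_{q\le Q}\max_\Gamma\sum_{v\in\Gamma}|\phi(v/N)h(\fn(v))|$ and $\cE(h)$ are negligible.
\end{lem}
\begin{proof}
Roughness gives $h\ll\exp(O(\cL^{1/3}))$. We count the $v\in\Gamma$, $|v|\ll N$, with $h(\fn(v))\ne0$.

If $v$ is not primitive, it is divisible by a prime $z_0\le p\ll N$. There are $O(N^2/qp)$ such $v$ for each $p|q$, and $O(N^2/qp^2+N/p)$ for each $p\nmid q$. If $v$ is primitive and $p^2|C(v)$, then $z_0\le p\ll N^{3/2}$, and $p\nmid q$ by (\ref{eq:trans}). By Hensel's lemma, $v$ lies in one of at most three lattices of index $qp^2$, and Lemma \ref{lem:lat}(i) applies.

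In all there are $O(N^2\cL/qz_0+N^{3/2})$ vectors. This proves the first claim. The second follows from it and from (\ref{eq:sq}).
\end{proof}

The treatment of the remainder terms in the next lemma is as in \cite{Da}.

\begin{lem}\label{lem:I}
Let $c$ be tame and supported on norms at most $N^{2-2\eta}$. Let $\psi$ be a smooth real function on $\R^+$ with $|\psi(t)|+|t\psi'(t)|\ll\cL^{O(1)}$. Then $\cE(c*(\psi1_{z_0}))$ is negligible.
\end{lem}
\begin{proof}
By Lemma \ref{lem:sq}, we may assume that $c$ is supported on ideals $\fa$ of squarefree norm. Let $\Gamma_\fa=\{v:\omega(v)\in\fa\fc\}$. Since $\mathcal O_K/\fa=\Z/\Nm\fa$, the generators $c_0$, $c_0\vartheta$ of $\fc$ generate $\fc/\fa\fc$ as a group. Thus $\Gamma_\fa$ has index $\Nm\fa$. By (\ref{eq:trans}), $\Gamma\cap\Gamma_\fa$ has index $q\Nm\fa$. Let $\lambda_\fa$ be the length of a shortest non-zero vector of $\Gamma_\fa$, and put $\phi_\fa(u)=\phi(u)\psi(X|C(u)|/\Nm\fa)$.

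The coefficient of $c(\fa)$ in $\cA_\Gamma$ is the sum of $\phi_\fa(v/N)$ over the $v\in\Gamma\cap\Gamma_\fa$, $v\equiv v_0$, such that $C(v)$ has no prime factor below $z_0$. Let $k$ be a product of distinct primes $p<z_0$, $p\nmid W$. The condition $k|C(v)$ selects at most $k^2$ cosets of a sublattice of $\Gamma_\fa$. Its density is multiplicative in $k$, and equals $1/p$ at $p|q$ and $g(p)$ at $p\nmid q$. Apply Lemma \ref{lem:lat}(ii) and the fundamental lemma to the positive and negative parts of $\phi_\fa$. The coefficient equals
\[\frac{N^2\Pi_C\gamma(q)}{W^2q\,\Nm\fa}\Big(\int\phi_\fa+O_A(\cL^{-A})\Big)+O\big(N^{o(1)}(1+N/\lambda_\fa)\big).\]
By (\ref{eq:rough}), the coefficient of $c(\fa)$ in $\cB$ is $\Pi_K(\Nm\fa)^{-1}(\int\phi_\fa+O_A(\cL^{-A}))$. Hence the main terms cancel in $\cE$. Finally, $\lambda_\fa\ll N^{1-\eta}$, and so
\[\sum_\fa\Big(1+\frac N{\lambda_\fa}\Big)\ll N\sum_{0<|u|\ll N^{1-\eta}}\frac{\tau(\fn(u))}{|u|}\ll N^{2-\eta+o(1)} .\]
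This remains negligible after summation over $q\le Q$.
\end{proof}

\subsection{Bilinear bounds}
\begin{prop}\label{prop:II}
For every $A>0$ there is an $A'$ with the following property. Let $X^{1/3+\eta}\le B\le X^{1/2-\eta}$. Let $c$ and $f$ be tame, with $f$ supported on norms in $[B/2,4B]$. Suppose that
\begin{equation}\label{eq:sw}
\sum_\fb f(\fb)\chi(\fb)\ll B\cL^{-A'}
\end{equation}
for every Hecke character with $\|\chi\|\le\cL^{A'}$. Then
\[\sum_{q\le Q}\max_\Gamma|\cA_\Gamma(c*f)|\ll N^2\cL^{-A}.\]
\end{prop}
\begin{proof}
Put $V=B^{1/3}$, $U=N/V$, $D_0=V^2/qU$ and $Y=\cL^{2A+30}$. The bounds on $B$ give
\begin{equation}\label{eq:ranges}
D_0\ge N^{2\eta},\qquad U\ge Q^4V .
\end{equation}
By Lemma \ref{lem:sq} and (\ref{eq:sq}), we may assume that $c$ and $f$ are supported on squarefree norms. By Lemma \ref{lem:sq} and (\ref{eq:trans}), we may also discard the terms with $\gcd(C(v),q)>1$.

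\medskip\noindent\emph{Coordinates.}
Consider the factorizations $\fn(v)=\fa\fb$ with $\fb$ in a given ideal class. Write $\fb=\beta\fe^{-1}$, where $\fe$ is a fixed ideal and $\beta\in\fe$. Choose a smooth real function $\Psi$ on $(K\otimes\R)^\times$, homogeneous of degree $0$ and supported where all conjugates are comparable, such that $\sum_\epsilon\Psi(\epsilon\beta)=1$, the sum being over the units. We sum over all choices of $\beta$ with the weight $\Psi(\beta)$. Put $\alpha=\omega(v)/\beta\in\fc\fe^{-1}$. The conjugates of $\beta$ have size $\asymp V$, and those of $\alpha$ have size $\asymp U$. Since $\Nm\fa$ and $\Nm\fb$ are squarefree, $\alpha$ and $\beta$ are primitive in their lattices.

Let $\jmath_1,\jmath_2,\jmath_3$ be rational coordinates on $K$ taking $\omega(x,y)$ to $(x,y,0)$. The conditions on $\alpha$, $\beta$ are
\[\jmath_3(\alpha\beta)=0,\qquad(\jmath_1,\jmath_2)(\alpha\beta)\in v_0+W\Z^2,\qquad\jmath_\Gamma(\alpha\beta)\equiv0\bmod q,\]
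where $\jmath_\Gamma$ is an integral combination of $\jmath_1$, $\jmath_2$ that is primitive modulo $q$. We dispose of the second condition by fixing the classes of $\alpha$ and $\beta$ modulo a constant multiple of $W$.

Identify $\beta$ with a vector $\bb\in\Z^3$ through a basis of $\fe$. Then $\jmath_3(\alpha\beta)$ equals $\ba\cdot\bb$ times a rational factor from a fixed finite set, where $\ba\in\Z^3$ is primitive and depends only on $\alpha$. Fix this factor. Now $\alpha$ is a fixed invertible linear function of $\ba$, which we extend to all $\ba\in\Z^3$. As $q$ is prime to $W$, the maps $\ba\mapsto\alpha$, $\bb\mapsto\beta$ and $\jmath$ are all isomorphisms modulo $q$.

Write $\ba\sim\bb$ if $\ba\cdot\bb=0$, $\jmath_\Gamma(\alpha\beta)\equiv0\bmod q$, and $\alpha$, $\beta$ are units modulo $q$. We are left with $O(W^6)$ sums of the shape
\[S_\Gamma=\sum_{\ba\text{ primitive}}c'(\ba)\sum_{\bb:\ \ba\sim\bb}F(\bb)\Phi(\ba/U,\bb/V).\]
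Here $c'\ll\cL^2$, and $\Phi$ is a fixed smooth real function with compact support in $(\R^3\setminus\{0\})^2$. The function $F(\bb)$ is $f(\beta\fe^{-1})\Psi(\beta)$, restricted to a residue class. It is supported on primitive vectors, and does not depend on $q$ or $\Gamma$.

If $\alpha$ is a unit modulo $q$, the forms $\jmath_3(\alpha\beta)$ and $\jmath_\Gamma(\alpha\beta)$ in $\beta$ are independent modulo every $p|q$. Hence the congruence defines a sublattice of index $q$ in $\ba^\perp=\{\bb\in\Z^3:\ba\cdot\bb=0\}$. In the same way, if $\beta$ is a unit modulo $q$, it defines a sublattice $M_\bb$ of index $q$ in $\bb^\perp$.

\medskip\noindent\emph{Cauchy's inequality.}
For $D\in\Z$, let
\[\Sigma_D=\sum_{\substack{\ba\sim\bb,\ \ba\sim\bb'\\ \bb\times\bb'=qD\ba}}F(\bb)F(\bb')\,\Phi(\ba/U,\bb/V)\,\Phi(\ba/U,\bb'/V),\]
where $\ba$ is not required to be primitive. It vanishes unless $D\ll D_0$. We claim that
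\begin{equation}\label{eq:cs}
|S_\Gamma|^2\ll\cL^4U^3\sum_D\Sigma_D .
\end{equation}
Indeed, let $\ba=t\ba_1$ with $\ba_1$ primitive. If $\ba\sim\bb$ and $\ba\sim\bb'$, then $\gcd(t,q)=1$ and $\bb\times\bb'\in q\Z\ba_1$. For primitive $\bb$, $\bb'$, the further condition $\bb\times\bb'\in q\Z\ba$ says that they generate the same subgroup of $\ba^\perp/t\ba^\perp$. This is an equivalence relation. The contribution of $\ba$ to $\sum_D\Sigma_D$ is therefore a sum of squares. When $t=1$, it is the square of the inner sum in $S_\Gamma$. Thus (\ref{eq:cs}) follows from Cauchy's inequality.

The lattice $M_\bb$ has covolume $q|\bb|$, and contains two independent vectors of length $O(qV)$. By (\ref{eq:ranges}), it has $O(U^2/qV)$ points of length $O(U)$. Given $\ba$, $\bb$ and $D$, the vector $\bb'$ is determined modulo $\Z\bb$, and so has $O(1)$ possible values. Therefore
\begin{equation}\label{eq:triv}
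\Sigma_D\ll\cL^4N^2/q .
\end{equation}
We use this bound for $|D|\le D_0/Y$.

\medskip\noindent\emph{The terms with $|D|>D_0/Y$.}
Eliminate $\ba=\bb\times\bb'/qD$, and put $m=q^2|D|$. The conditions $\ba\in\Z^3$, $\ba\sim\bb$, $\ba\sim\bb'$ depend only on $\bb$ and $\bb'$ modulo $m$. Let $\theta(\bb,\bb')$ be their indicator function on the classes modulo $m$ that contain primitive vectors. It is a symmetric matrix.

For primitive $\bb$, the map $\bb'\mapsto\bb\times\bb'$ takes $\Z^3$ onto $\bb^\perp$. If $\theta(\bb,\bb')=1$, then $\bb\times\bb'$ lies in $qDM_\bb$, which has index $q^3D^2$ in $\bb^\perp$ and contains $m\bb^\perp$. The row sums of $\theta$ are thus at most $m^3/q^3D^2$, and so is its operator norm. By Parseval's identity modulo $m$, it follows that
\begin{equation}\label{eq:schur}
\Big|\sum_{\bb,\bb'}\theta(\bb,\bb')F_1(\bb)F_2(\bb')\Big|\le\frac1{q^3D^2}\sum_{\substack{\xi\in\R^3/\Z^3\\ m\xi=0}}\big(|\widehat F_1(\xi)|^2+|\widehat F_2(\xi)|^2\big)
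\end{equation}
for any $F_1$, $F_2$ supported on finitely many primitive vectors.

With $\mathbf x=\bb/V$ and $\mathbf x'=\bb'/V$, we have $\ba/U=(D_0/D)\,\mathbf x\times\mathbf x'$. The smooth factor in $\Sigma_D$ is therefore a function of $(\mathbf x,\mathbf x')$ with bounded support, whose $j$th derivatives are $O_j(Y^j)$. Its Fourier transform is $\ll(1+|\zeta|/Y)^{-4}(1+|\zeta'|/Y)^{-4}$. Put
\[\sigma(r,\zeta)=V^{-6}\sum_{\xi\text{ of order }r}|\widehat F(\xi+\zeta/V)|^2,\qquad d\nu(\zeta)=(1+|\zeta|/Y)^{-4}\,d\zeta .\]
The measure $\nu$ has mass $O(Y^3)$, and $V^6/q^3D_0^2=N^2/q$. Fourier inversion and (\ref{eq:schur}) now give
\begin{equation}\label{eq:big}
\Sigma_D\ll\frac{N^2}q\,Y^5\int\sum_{r|q^2D}\sigma(r,\zeta)\,d\nu(\zeta).
\end{equation}

\medskip\noindent\emph{The average over $q$ and $D$.}
The bounds (\ref{eq:triv}) and (\ref{eq:big}) do not depend on $\Gamma$. For given $r$, there are $\ll D_0\gcd(r,q^2)/r$ values $0<|D|\ll D_0$ with $r|q^2D$. Also $U^3D_0=N^2/q$. From (\ref{eq:cs}) and Cauchy's inequality in $q$, we obtain
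\begin{equation}\label{eq:tot}
\Big(\sum_{q\le Q}\max_\Gamma|S_\Gamma|\Big)^2\ll\cL^{10}N^4\Big(\frac1Y+Y^5\int\sum_r\varpi(r)\sigma(r,\zeta)\,d\nu(\zeta)\Big),
\end{equation}
where $r\ll QV^2/U\le V/Q^3$ and
\[\varpi(r)=\sum_{q\le Q}\frac{\gcd(r,q^2)}{qr}.\]
Plainly $\varpi(r)\le Q^2/r$. Since $\gcd(r,q^2)\le r^{1/2}\gcd(r,q)$, we also have $\varpi(r)\ll\cL\tau(r)r^{-1/2}\ll\cL r^{-1/3}$. Hence, by Lemma \ref{lem:ls},
\[\sum_{R\le r<2R}\varpi(r)\sigma(r,\zeta)\ll\cL^5\big(R^{-1/3}+Q^2R/V\big).\]
The sum over all $r\ge R$ is thus $\ll\cL^5(R^{-1/3}+Q^{-1})$. Put $Y_1=Y^{27}$. The region $|\zeta|>Y_1$ has $\nu$-measure $O(Y^4/Y_1)$. The terms with $r>Y_1$ or $|\zeta|>Y_1$ therefore contribute $O(\cL^5/Y)$ to the bracket on the right of (\ref{eq:tot}).

It remains to consider $\xi$ of order $r\le Y_1$ and $|\zeta|\le Y_1$. Split $\widehat F(\xi+\zeta/V)$ into residue classes to a modulus $r'\ll rW$. On each class we have a sum
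\[\sum_{\beta\equiv\beta_1\bmod r'\fe}f(\beta\fe^{-1})\Psi_1(\beta/V),\]
where $\Psi_1$ is supported in a fixed compact subset of $(K\otimes\R)^\times$ and has $j$th derivatives $O_j(Y_1^j)$. The ideals that occur are $z_0$-rough, and so prime to $r'$. The total weight attached to an ideal is a smooth, compactly supported function of its image in the id\`ele class group modulo $r'$. Fourier inversion on that group writes this weight as an integral of Hecke characters modulo $r'$, with coefficients $\ll_jY_1^{O_j(1)}\|\chi\|^{-j}$. Use (\ref{eq:sw}) for $\|\chi\|\le\cL^{A'}$, and the trivial bound $O(B\cL^2)$ otherwise. We get
\[\widehat F(\xi+\zeta/V)\ll V^3Y_1^{O(1)}\cL^{2-A'},\]
with an absolute exponent of $Y_1$. For $A'$ large, this is $O(V^3Y_1^{-3})$, and these terms also contribute $O(\cL^5/Y)$.

The right side of (\ref{eq:tot}) is thus $O(\cL^{15}N^4/Y)$. There are $O(\cL^6)$ sums $S_\Gamma$, and so the proposition follows.
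\end{proof}

Let $\cR$ be the indicator function of $(X^{1/3+\eta},X^{1/2-\eta}]$. As in \cite{HB2}, we find main terms by comparing one factor with a sifted sequence.

\begin{cor}\label{cor:II}
If $c$ is tame and $d$ is regular, then $\cE(c*(\cR d))$ is negligible.
\end{cor}
\begin{proof}
Cut the support of $\cR$ into $O(\cL)$ intervals, each inside some $(B,2B]$, and let $d_1$ be the restriction of $d$ to one of them. Given $A$, take $A'\ge A+5$ as in Proposition \ref{prop:II}, and put $Z=\cL^{2A'+1}$. Let $k$ be smooth, supported on $[-1,1]$, with integral $1$. Define
\[\psi(t)=\frac Z{\Pi_K}\sum_\fb\frac{d_1(\fb)}{\Nm\fb}\,k\Big(Z\log\frac t{\Nm\fb}\Big),\qquad f=d_1-\psi1_{z_0}.\]
The sum has $O(B/Z)$ terms. Thus $\psi\ll\cL^2$ and $t\psi'(t)\ll Z\cL^2$, and $f$ is tame.

Let $\chi=\chi_0\Nm^{it}$, with $\chi_0$ normalized and $\|\chi\|\le\cL^{A'}$. If $\chi_0$ is not principal, (\ref{eq:sw}) follows by partial summation, since $d$ and $1_{z_0}$ are regular. If $\chi_0$ is principal, then (\ref{eq:rough}) gives
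\[\sum_\fb(\psi1_{z_0})(\fb)\,\Nm\fb^{it}=\sum_\fb d_1(\fb)\,\Nm\fb^{it}\int k(u)e^{(1+it)u/Z}du+O(B\cL^{-A'}).\]
The integral is $1+O(\cL^{A'}/Z)$, so that (\ref{eq:sw}) holds again.

Proposition \ref{prop:II} now bounds $\cA_\Gamma(c*f)$. Only ideals with $\Nm\fa\ll X/B\le N^{2-3\eta}$ play a role. Mellin inversion of $\Omega$ and (\ref{eq:sw}) give $\cB(c*f)\ll\cL^{4-A'}$. Hence $\cE(c*f)\ll N^2\cL^{-A}$. Lemma \ref{lem:I} deals with $c*(\psi1_{z_0})$.
\end{proof}

\section{Prime values of a cubic form on lattices of large index}\label{sec:bv}
We begin with a version of the fundamental theorem of Harman's sieve (\cite{Ha}, Chapter 3). The identity (\ref{eq:duh}) spares us the usual separation of variables.

\begin{lem}\label{lem:harman}
Let $u\ll\cL$ be a real function supported on $z$-rough ideals of norm at most $X^{2/3-2\eta}$. Then $\cE(u*1_z)$ is negligible.
\end{lem}
\begin{proof}
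Put $T=X^{1/2+2\eta}$. If $c$ is tame and supported on norms in $(T,X^{2/3-2\eta}]$, then $c*d=c*(\cR d)$ on ideals of norm $\asymp X$. Corollary \ref{cor:II} thus applies to $c*d$ whenever $d$ is regular. Since $1_z$ is regular by Lemma \ref{lem:reg}, we may assume that $u$ is supported on norms at most $T$.

Let $\pi$ be the indicator function of the ideals whose norm is a prime in $[z_0,z)$. For $0\le t\le1$, put $E_t=\sum_{j\ge0}(-t)^j\pi^{*j}/j!$. This is a multiplicative function, with $E_t(\fp^j)=(-t)^j/j!$ when $\pi(\fp)=1$. The function $E_t*1_{z_0}$ satisfies the conditions of Lemma \ref{lem:reg}, and $E_1*1_{z_0}=1_z$ on squarefree norms. By Lemma \ref{lem:sq}, it is enough to treat $u*E_1*1_{z_0}$.

Let $u_t$ be the restriction of $u*E_t$ to norms at most $T$. Let $c_t$ be the restriction of $u_t*\pi$ to norms greater than $T$. Then $\frac{d}{dt}u_t=c_t-u_t*\pi$, and so $\frac d{dt}(u_t*E_{1-t})=c_t*E_{1-t}$. Integrating, we find that
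\begin{equation}\label{eq:duh}
u*E_1*1_{z_0}=u_1*1_{z_0}-\int_0^1c_t*(E_{1-t}*1_{z_0})\,dt .
\end{equation}
The supports of $u$ and $E_t$ involve disjoint sets of primes. Hence $u_t\ll\cL$ and $c_t\ll\cL^2$. Lemma \ref{lem:I} applies to the first term on the right. Since $Tz\le X^{2/3-2\eta}$, our opening remark applies to the integrand, uniformly in $t$.
\end{proof}

\begin{thm}\label{thm:bv}
Let $C$, $v_0$ and $\phi$ be as above, with $\phi\ge0$ and $\int\phi=1$. For $N$ large there are a real function $\rho$ on $\{v\in\Z^2:\phi(v/N)\ne0\}$ and a number $M$, with
\[\frac{N^2}{10\,W\varphi(W)\cL}\le M\ll N^2,\]
such that the following hold.

(i) $-O(1)\le\rho\le1$, and $\rho(v)\le0$ unless $C(v)$ is prime.

(ii) $\rho(v)=0$ if $C(v)$ has a prime factor $p\le Q$.

(iii) For every $A$,
\[\sum_{q\le Q}\max_\Gamma\Big|\sum_{\substack{v\in\Gamma\\ v\equiv v_0\bmod W}}\phi(v/N)\rho(v)-\frac{\gamma(q)}qM\Big|\ll_A\frac{N^2}{\cL^A}.\]
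\end{thm}
\begin{proof}
Let $\mu$ and $\Lambda$ be the M\"obius and von Mangoldt functions of $K$, restricted to $z$-rough ideals. Write $\mu=\mu'+\mu''$ and $\Lambda=\Lambda'+\Lambda''$, where $\mu'$, $\Lambda'$ are the restrictions to norms at most $X^{1/3-\eta}$. Put $d=\mu''*1_z$. On ideals of norm $\asymp X$, Vaughan's identity reads
\[\Lambda=\mu'*(1_z\log)-\mu'*\Lambda'*1_z+\Lambda''*d .\]
Let $u_0$ be the indicator function of the $z$-rough ideals with norm in
\[(X^{1/3-\eta},X^{1/3+\eta}]\cup(X^{1/2-\eta},X^{1/2+\eta}],\]
and define
\[h=\mu'*(1_z\log)-\mu'*\Lambda'*1_z+d*(\cR\Lambda'')+\Lambda''*(\cR d)-2^8(\log X)\,u_0*1_z .\]

A $z$-rough ideal of norm $\asymp X$ has at most seven prime factors, and so each term of $\Lambda''*d$ is at most $2^7\log X$ in absolute value. At most one of the two factors in such a term lies in the support of $\cR$. If neither does, then the smaller one lies in the support of $u_0$. Therefore
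\begin{equation}\label{eq:sandwich}
\Lambda-2^9(\log X)\,u_0*1_z\le h\le\Lambda
\end{equation}
on ideals of norm $\asymp X$.

We check that $\cE(h)$ is negligible. Lemma \ref{lem:harman} covers the second and fifth terms. It also covers the first, which equals $(\mu'*1_z)\log-(\mu'\log)*1_z$: multiplication by $\log$ amounts to replacing $\phi$ by $\phi\log X+\phi\log|C|$. The function $\Lambda''$ is regular by (\ref{eq:mitsui}). Away from the unit ideal, $d=-\mu'*1_z$. By Lemma \ref{lem:reg}, its sum in (\ref{eq:reg}) is $\ll_AX^{1/3-\eta}+x\cL^{-A}$, and so $d$ is regular. Corollary \ref{cor:II} now covers the third and fourth terms.

Put
\[\rho(v)=\frac{h(\fn(v))}{2\log X}\ \text{ if $C(v)$ is squarefree},\qquad M=\frac{\kappa\cB(h)}{2\log X},\]
and $\rho(v)=0$ for the other $v$. Then (i) follows from (\ref{eq:sandwich}), (ii) holds because $z>Q$, and (iii) follows from the bound on $\cE(h)$ and Lemma \ref{lem:sq}.

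By the prime ideal theorem, $\cB(\Lambda)\sim1$. By the same theorem, for norms above $X^{1/4}$ the $z$-rough ideals have the same asymptotic density as the $z$-rough integers. This density is at most $1/\log z$, since Buchstab's function is at most $1$. Thus
\[\cB(u_0*1_z)\le\frac{1+o(1)}{\log z}\sum_\fm\frac{u_0(\fm)}{\Nm\fm}\le\frac{196\,\eta+o(1)}{\log X}.\]
By (\ref{eq:sandwich}), $0.89\le\cB(h)\le1+o(1)$. As $\log X=3\cL$, the bounds on $M$ follow.
\end{proof}

\section{Prime values of cubic and linear forms together}\label{sec:main}
Let $P_1,\dots,P_n$ be an admissible system of linear and cubic forms. Choose $v_0$ so that every $P_i(v_0)$ is prime to $W$. Let $\phi\ge0$ be smooth, with integral $1$ and with compact support on which no $P_i$ vanishes. If $P_i$ is cubic, let $\rho_i$ be given by Theorem \ref{thm:bv}. If $P_i$ is linear, let $\rho_i(v)$ be $1$ when $P_i(v)$ is prime and $0$ otherwise.

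Let $G\ge0$ be a non-zero smooth function with compact support in the open simplex $u_i>0$, $\sum u_i<1$. Put $\delta=\eta/4$ and $R=N^\delta$, so that $R^2=Q$. For $I\subset\{1,\dots,n\}$ and $t_i\ge0$, define
\[J_I=\int\Big(\int G\prod_{i\in I}du_i\Big)^2\prod_{i\notin I}du_i,\qquad H(t_1,\dots,t_n)=\int_{u_i\ge t_i\ \forall i}G\,du .\]
We give each $v\equiv v_0\bmod W$ the weight
\[w(v)=\phi(v/N)\Big(\sum_{d_i|P_i(v)\ \forall i}\mu(d_1)\cdots\mu(d_n)\,H\Big(\frac{\log d_1}{\log R},\dots,\frac{\log d_n}{\log R}\Big)\Big)^2,\]
where $\mu$ is now the ordinary M\"obius function. Let $\mathbb P$ and $\E$ refer to the probability measure proportional to $w$.

\begin{lem}\label{lem:sums}
As $N\to\infty$,
\begin{align*}
\E\rho_i&=\delta J_{\{i\}}/J_\emptyset+o(1)&&\text{if $P_i$ is linear},\\
\E\rho_i\rho_j&=\delta^2J_{\{i,j\}}/J_\emptyset+o(1)&&\text{if $P_i$, $P_j$ are linear and $i\ne j$},\\
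\E\rho_i&\ge\tfrac1{10}\delta J_{\{i\}}/J_\emptyset-o(1)&&\text{if $P_i$ is cubic}.
\end{align*}
\end{lem}
\begin{proof}
Let $I$ be empty, a single index, or a pair of indices of linear forms. Put $a(v)=\phi(v/N)\prod_{i\in I}\rho_i(v)$ for $v\equiv v_0$, and $a(v)=0$ otherwise. On the support of $a$, the values $P_i(v)$ with $i\in I$ have no prime factor $p\le Q$. Thus only $d_i=1$ occurs for $i\in I$.

On expanding the square, we need the sum of $a(v)$ over the $v$ such that $h_j|P_j(v)$ for all $j\notin I$. Here the $h_j=\operatorname{lcm}(d_j,d_j')$ are squarefree and prime to $W$, and their least common multiple $q$ is at most $Q$. Each $q$ arises $\tau(q)^{O(1)}$ times. Let $n_j(p)$ be the number of zeros of $P_j$ on the projective line modulo $p$. We claim that, with a negligible total error, the sum is
\begin{equation}\label{eq:mass}
M_I\prod_{p|q}g_p(\{j:p|h_j\}),
\end{equation}
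where $g_p(\{j\})=n_j(p)/p+O(p^{-2})$, and $g_p(S)\ll p^{-2}$ for $|S|\ge2$. We claim also that
\begin{equation}\label{eq:MI}
M_I\sim\frac{N^2}{W^2}\Big(\frac W{\varphi(W)\cL}\Big)^{|I|},
\end{equation}
except that for a cubic index $M_I$ is only at least one tenth of the right side.

A prime $p\nmid W$ that divides two of the values $P_j(v)$ divides $v$. For $I=\emptyset$, the claims follow by counting in residue classes modulo $qW$.

Let $I\ne\emptyset$. Then $a(v)=0$ whenever a prime $p\le Q$ divides $v$, and we take $g_p(S)=0$ for $|S|\ge2$. If the $h_j$ are pairwise coprime, our conditions define a union of $\prod_j\prod_{p|h_j}n_j(p)$ lattices $\Gamma=\Z u+q\Z^2$. These are disjoint on the support of $a$, and have $\gcd(P_i(u),q)=1$ for $i\in I$. It is enough to show that
\[\sum_{q\le Q}\max_\Gamma\Big|\sum_{v\in\Gamma}a(v)-\frac{\gamma_I(q)}qM_I\Big|\]
is negligible, for a multiplicative $\gamma_I$ with $\gamma_I(p)=1+O(1/p)$. Indeed, each term is $O(N^2\tau(q)/q)$, and so Cauchy's inequality allows us to insert the factor $\tau(q)^{O(1)}$. There are three cases.

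For a cubic index, this is Theorem \ref{thm:bv}.

For one linear index $i$, fix the prime $P_i(v)\equiv P_i(v_0)\bmod W$. Then $v$ runs along a line, on which the conditions select one class modulo $qW$. We may take $\gamma_I=1$, with an error $O(1)$ on each line. The prime number theorem in progressions gives (\ref{eq:MI}).

For two linear indices $i$, $j$, take $p'=P_i(v)$ and $p''=P_j(v)$ as coordinates. Let $\Delta$ be the absolute value of their determinant; its prime factors divide $W$. The condition $v\in v_0+W\Z^2$ confines $(p',p'')$ to $\Delta$ pairs of reduced classes modulo $\Delta W$. The condition $v\in\Gamma$ becomes $P_i(u)p''\equiv P_j(u)p'\bmod q$. For each $p'$, apply the Bombieri--Vinogradov theorem (\cite{IK}, Theorem 17.1) to the sum over $p''$. This gives what we need with $\gamma_I(q)=q/\varphi(q)$. The Jacobian is $\Delta$ and $\varphi(\Delta W)=\Delta\varphi(W)$, and so (\ref{eq:MI}) holds.

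We now sum the main terms (\ref{eq:mass}), following \cite{Po}, Lemma 4.1. With $t_i=0$ for $i\in I$, write
\[H(t)=\int\widetilde H(\xi)\exp\Big(-\sum_{j\notin I}(1+i\xi_j)t_j\Big)d\xi,\]
where $\widetilde H$ decays rapidly. Put $s_j=(1+i\xi_j)/\log R$, and define $s_j'$ from $\xi'$ in the same way. The total is $M_I$ times the integral of $\widetilde H(\xi)\widetilde H(\xi')$ against
\[\prod_{p\nmid W}\Big(1-\sum_{j\notin I}\frac{n_j(p)}p\big(p^{-s_j}+p^{-s_j'}-p^{-s_j-s_j'}\big)+O(p^{-2})\Big).\]
This product is $O(\cL^{O(1)})$, and so we may restrict to $|\xi|,|\xi'|\le\cL^{1/2}$. By the prime ideal theorem, $\sum_{p\nmid W}(n_j(p)-1)p^{-1-s}=o(1)$ uniformly for $\Re s>0$, $|s|\le1$. We may thus replace $n_j(p)$ by $1$ and compare with the Riemann zeta function near its pole. The product is
\[(1+o(1))\Big(\frac{\varphi(W)}W\log R\Big)^{|I|-n}\prod_{j\notin I}\frac{(1+i\xi_j)(1+i\xi_j')}{2+i\xi_j+i\xi_j'} .\]
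The integral of the last product against $\widetilde H(\xi)\widetilde H(\xi')$ equals the integral over $t_j\ge0$ of the square of $(\prod_{j\notin I}\partial_j)H$. This is $J_I$. Divide the result for $I$ by the result for $\emptyset$, and use (\ref{eq:MI}).
\end{proof}

The following choice of $G$ is modelled on that in \cite{Ma}.

\begin{lem}\label{lem:G}
For $n$ large, there is a symmetric $G$ as above such that
\[nJ_{\{1\}}/J_\emptyset\ge\tfrac1{10}\log n,\qquad J_{\{1,2\}}J_\emptyset\le(1+\epsilon_n)J_{\{1\}}^2,\]
where $\epsilon_n\to0$ as $n\to\infty$.
\end{lem}
\begin{proof}
The $J_I$ are continuous in $G$ for the $L^2$ norm, so we may ignore smoothness. Let $T=\sqrt n$, and let $g(t)=1/(1+t)$ on $[0,T]$ and $0$ elsewhere. Put $a=\int g=\log(1+T)$, $b=\int g^2\in[\frac12,1]$ and $S=4na$. Let $G$ be the restriction of $\prod g(Su_i)$ to the simplex. Dropping the restriction gives
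\[J_I\le(a/S)^{2|I|}(b/S)^{n-|I|}.\]

The probability density $g^2/b$ has mean at most $2a$ and variance at most $2T$. By Chebyshev's inequality, a sum of $n-1$ independent samples is at most $3na$ with probability $1-o(1)$. When $S(u_2+\dots+u_n)\le3na$, the restriction has no effect on the integral over $u_1$, because $T\le na$. Hence
\[J_{\{1\}}\ge(1-o(1))(a/S)^2(b/S)^{n-1}.\]
This gives the second inequality. It also gives $nJ_{\{1\}}/J_\emptyset\ge(1-o(1))a/4$, and thus the first.
\end{proof}

\begin{thm}\label{thm:main}
For all $r\ge1$ and $m\ge0$ there are $k=k(r)$ and $\ell=\ell(r,m)$, with $k(1)=1$, such that the following holds. Let an admissible system consist of $k$ cubic forms and of $m$ disjoint sets of $\ell$ linear forms each. Then every non-empty open cone in $\R^2$ contains infinitely many $v\in\Z^2$ at which at least $r$ of the cubic forms, and at least one linear form from each of the $m$ sets, take prime values.
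\end{thm}
\begin{proof}
Take $\phi$ with support in the cone. Let $Y_0$ be the number of cubic forms that are prime at $v$, and let $Y_b$ be the number of forms in the $b$th set that are prime at $v$.

We take $G=G_0G_1\cdots G_m$. Here $G_0$ depends on the variables of the cubic forms, and is supported where their sum is less than $1/2$. For $b\ge1$, $G_b$ depends on the variables of the $b$th set, and is supported where their sum is less than $1/2m$. If $I$ lies within one of these groups, then $J_I/J_\emptyset$ depends only on the corresponding factor. Shrinking the support of that factor by a ratio $t$ multiplies $J_I/J_\emptyset$ by $t^{|I|}$.

If $r=1$, let $k=1$ and let $G_0$ be any fixed bump function. If $r>1$, take $k$ large with $\delta\log k\ge200r$, and let $G_0$ be the function of Lemma \ref{lem:G}, shrunk by $1/2$. By Theorem \ref{thm:bv}(i), $Y_0$ is at least the sum of the $\rho_i$ over the cubic forms. In either case, Lemma \ref{lem:sums} gives $\E Y_0\ge r-1+c$ for $N$ large, with an absolute constant $c>0$. Since $Y_0\le k$,
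\begin{equation}\label{eq:pos}
\mathbb P(Y_0\ge r)\ge c/k .
\end{equation}
This lower bound does not depend on $\ell$.

For $b\ge1$, let $G_b$ be the function of Lemma \ref{lem:G} in $\ell$ variables, shrunk by $1/2m$. By Lemma \ref{lem:sums}, $\E Y_b$ tends to a limit $y\ge(\delta\log\ell)/20m$, and
\[\E Y_b^2\le y+(1+\epsilon_\ell)y^2+o(1).\]
Chebyshev's inequality gives $\mathbb P(Y_b=0)\le1/y+\epsilon_\ell+o(1)$. Choose $\ell$, in terms of $r$ and $m$ alone, so that $m(1/y+\epsilon_\ell)<c/2k$. By (\ref{eq:pos}), for every large $N$ there is a $v$ with $\phi(v/N)\ne0$, $Y_0\ge r$ and $Y_1,\dots,Y_m\ge1$.
\end{proof}

\section{Exceptional forms. Prime arguments.}
\begin{cor}\label{cor:one}
There is an absolute constant $E$ with the following property. For every irreducible cubic form $C$, there are at most $E$ linear forms $L$ such that $(C,L)$ is admissible and (\ref{eq:H}) fails for it.
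\end{cor}

\begin{cor}\label{cor:many}
For every $m\ge1$ there are $c_m,\delta_m>0$ with the following property. Let $C$ be an irreducible cubic form, and let $S$ be a set of $n$ pairwise non-proportional linear forms. Then there are at most $c_mn^{m-\delta_m}$ subsets $\{L_1,\dots,L_m\}$ of $S$ such that $(C,L_1,\dots,L_m)$ is admissible and (\ref{eq:H}) fails for it.
\end{cor}
\begin{proof}[Proof of both corollaries]
Let $\ell=\ell(1,m)$, and let $P$ be the product of the primes up to $m\ell+3$. For each subset in question, there is a class $u$ modulo $P$ at which $CL_1\cdots L_m$ is prime to $P$. The subsets that share a given $u$ are the edges of an $m$-uniform hypergraph on $S$.

Suppose that this hypergraph contains all the transversals of $m$ disjoint sets of $\ell$ forms each. These forms and $C$ make up an admissible system: the class $u$ serves for $p|P$, and for larger $p$ their product is a non-zero polynomial modulo $p$ of degree less than $p$. By Theorem \ref{thm:main} and the pigeonhole principle, some transversal satisfies (\ref{eq:H}) together with $C$. This is a contradiction.

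For $m=1$, it follows that there are fewer than $P^2\ell$ exceptional forms up to sign. For general $m$, we use Erd\H{o}s's theorem (\cite{Er}): an $m$-uniform hypergraph on $n$ vertices with no complete $m$-partite subhypergraph having parts of size $\ell$ has $O_{m,\ell}(n^{m-\ell^{1-m}})$ edges.
\end{proof}

Suppose that $C$ is admissible, and let $S$ consist of the primitive linear forms, up to sign, with coefficients below a growing bound. Admissibility is then a condition at the primes up to $m+3$, which holds for a positive proportion of the subsets. Corollary \ref{cor:many} therefore gives (\ref{eq:H}) for $100\%$ of the admissible systems $(C,L_1,\dots,L_m)$.

\begin{cor}\label{cor:pq}
For every cubic field $K$ there is an irreducible cubic form $C\in\Z[x,y]$, with a zero over $K$, such that $C(p,p')$ is a positive prime for infinitely many pairs of positive primes $p$, $p'$.
\end{cor}
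\begin{proof}
Let $\ell=\ell(1,1)$. We borrow a device from \cite{HB1}: there are distinct positive integers $b_1,\dots,b_\ell$ such that $b_i-b_j$ divides $b_i$ whenever $i\ne j$. Indeed, if $b_1,\dots,b_s$ have this property and $B$ is their product, then $B,B+b_1,\dots,B+b_s$ have it too. Put $D=\prod_{i<j}(b_i-b_j)$.

Let $C_0$ be an irreducible cubic form with a zero over $K$ and with $C_0(1,0)=1$. The forms $C_0(x,Dy)$ and $x+b_iy$ all equal $1$ at $(1,0)$. Hence they make up an admissible system, and they are positive on a narrow cone about $(1,0)$. Apply Theorem \ref{thm:main} in this cone, but with $\ell$ replaced throughout by $2\ell(1,2)$, and with the linear forms divided into two sets of equal size. We obtain $i\ne j$ such that $p=x+b_iy$, $p'=x+b_jy$ and $C_0(x,Dy)$ are positive primes for infinitely many $(x,y)$. Now
\[x=p+a(p-p'),\qquad Dy=b(p-p'),\]
where $a=-b_i/(b_i-b_j)$ and $b=D/(b_i-b_j)\ne0$ are integers. Take $C(p,p')=C_0(p+a(p-p'),\,b(p-p'))$.
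\end{proof}

In particular, there are integers $a$ and $b$ such that $(p+a(p-p'))^3+2b^3(p-p')^3$ is prime for infinitely many pairs of primes $p$, $p'$.

\begin{cor}
For every $r$ there are distinct positive integers $a_1,\dots,a_r$ such that $x^3+a_1y^3,\dots,x^3+a_ry^3$ are all prime for infinitely many pairs of positive integers $x$, $y$.
\end{cor}
\begin{proof}
Let $a$ run over $k(r)$ positive integers that are not cubes. The forms $x^3+ay^3$ are irreducible, and all equal $1$ at $(1,0)$. Apply Theorem \ref{thm:main} with $m=0$ in the positive quadrant, and then the pigeonhole principle.
\end{proof}

\end{document}
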